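\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\inr}[1]{\langle #1 \rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\var}{{\rm var}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cW}{{\cal W}}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\tmu}{\tilde{\mu}}
\newcommand{\tnu}{\tilde{\nu}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}

\def \proof {\noindent {\bf Proof.}\ \ }
\def \endproof
{{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\par\medbreak}}

\begin{document}
\title{On Quadratic Processes Without Independence}
\author{Claude}
\date{Autonomous unpublished manuscript}
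\maketitle

\begin{abstract}
Let $X$ be an isotropic, log-concave random vector and let $\cB$ be a set of matrices. We bound $\sup_{B\in\cB}\big|\,|BX|^2-\E|BX|^2\big|$ by a chaining functional built from the moments of linear forms of $X$. There is no logarithmic loss, and no independence, symmetry or subgaussian assumption. This extends the theorem of Krahmer, Mendelson and Rauhut to every log-concave vector. It also shows that the $\gamma_2(T,\psi_2)$ estimate for the quadratic empirical process holds for uncorrelated, jointly log-concave samples. In addition, we prove that the centered moments of $\inr{AX,X}$ are dominated by those of its decoupled version, with an absolute constant. Both results follow from a structure theorem: every event of probability $e^{-p}$ carries a measure which is close to a translate of the law of $X$ by a point in a multiple of the $L_p$ centroid body.
\end{abstract}

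\section{Introduction}
Given a sample $X_1,...,X_k$ in $\R^n$ and a set $T\subset\R^n$, a basic problem is to estimate
\begin{equation} \label{eq:emp}
\sup_{t\in T}\left|\frac1k\sum_{i=1}^k\inr{X_i,t}^2-\E\inr{X_1,t}^2\right|.
\end{equation}
In convex geometry the sample usually comes from a measure which is {\it isotropic} (centered, with identity covariance) and has a {\it log-concave} density. Linear functionals then have subexponential tails, but their squares need not have any exponential moment.

For independent samples, Mendelson \cite{M05} bounded \eqref{eq:emp} using Talagrand's functional $\gamma_2(T,\psi_2)$ and the $\psi_1$ diameter of $T$, up to a logarithmic factor which he later removed \cite{M10}. The case of the sphere was settled in \cite{ALPT}, and finer chaining functionals were used in \cite{MP,M16}. All these arguments depend on the independence of the $X_i$.

One may instead regard the whole sample as a single random vector $X$. Then \eqref{eq:emp} is an instance of the supremum of the {\it quadratic process}
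$$
B\to Z_B=|BX|^2-\E|BX|^2,\qquad B\in\cB,
$$
where $\cB$ is a set of matrices of the same size and $|\ |$ is the Euclidean norm. Write $\|B\|$ for the operator norm and $d_{HS}(\cB)=\sup_{B\in\cB}\|B\|_{HS}$. The main general result on such processes is the following.

\begin{Theorem} \label{thm:KMR} \cite{KMR}
Let $X$ be isotropic, with independent coordinates of $\psi_2$ norm at most $L$. If $\Lambda=\gamma_2(\cB,\|\ \|)+\sup_{B\in\cB}\|B\|$, then
$$
\E\sup_{B\in\cB}|Z_B|\leq c(L)\left(d_{HS}(\cB)\Lambda+\Lambda^2\right).
$$
\end{Theorem}

Its proof starts with a decoupling inequality, which again requires independence. A general log-concave vector satisfies neither assumption on the coordinates.

\begin{Question} \label{qu:main}
Let $X$ be an arbitrary isotropic, log-concave vector. Is the quadratic process controlled by the one-dimensional marginals of $X$, with constants that do not depend on the dimension?
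\end{Question}

The question is of interest even for one quadratic form. Letwin \cite{Let} recently proved that $\var\inr{AX,X}\leq C\|A\|_{HS}^2$. The subsequent solution of the Kannan--Lov\'asz--Simonovits (KLS) conjecture \cite{SZ,BKL} bounds the $p$-th centered moment by $C(p\|A\|_{HS}+p^2\|A\|)$. This misses the subgaussian term $\sqrt p\|A\|_{HS}$, which is needed to obtain a $\gamma_2$ functional. That term is available under a subgaussian concentration assumption \cite{Ada}, but such an assumption fails already for the exponential measure.

To state our answer, recall that the $L_p$ centroid body $\cZ_p$ of $X$ is the convex body whose support function is $t\to\|\inr{X,t}\|_{L_p}$.

\begin{Definition}
For a matrix $B$ and $p\geq1$ let
$$
\|B\|_{(p)}=\sup_{|a|=1}\|\inr{BX,a}\|_{L_p}=\sup_{z\in\cZ_p}|Bz|.
$$
Set
$$
\gamma_X(\cB)=\inf\sup_{B\in\cB}\sum_{s\geq0}\min_{B'\in\cB_s}\|B-B'\|_{(2^s)},
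$$
where the infimum runs over all sequences of subsets $\cB_s\subset\cB$ with $|\cB_0|=1$ and $|\cB_s|\leq2^{2^s}$.
\end{Definition}

This is a matrix version of the functionals in \cite{MP,LT}. If $X$ is $L$-subgaussian then $\gamma_X(\cB)\leq CL\gamma_2(\cB,\|\ \|)$.

\vskip0.2cm
\noindent{\bf Theorem A.} {\it There is an absolute constant $C$ with the following property. Let $X$ be isotropic and log-concave, let $\cB$ be a set of matrices, and for $u\geq2$ put $\Lambda_u=\gamma_X(\cB)+\sup_{B\in\cB}\|B\|_{(u)}$. With probability at least $1-e^{-u}$,
$$
\sup_{B\in\cB}\left|\,|BX|^2-\E|BX|^2\right|\leq C\left(d_{HS}(\cB)\Lambda_u+\Lambda_u^2\right).
$$
The expectation of the supremum satisfies the same bound with $u=2$.}
\vskip0.2cm

Since $\|B\|_{(2)}=\|B\|$, the bound has exactly the form of Theorem \ref{thm:KMR}. In Section \ref{sec:applications} we deduce the logarithm-free $\gamma_2(T,\psi_2)$ estimate for \eqref{eq:emp}, and the resulting estimate for the diameter of random sections, whenever the $k\times n$ matrix with rows $X_i$ is isotropic and log-concave in $\R^{kn}$. Its rows need not be independent or identically distributed.

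Theorem A cannot be obtained by simply chaining moment estimates. The high moments of $Z_B-Z_{B'}$ are governed by events on which $|BX|$ itself is very large, and these have to be discarded. We therefore need a deviation inequality which improves when it is restricted to a convex set. Let $\cM_p$ be the set of symmetric matrices with $\|M\|\leq1$ and $\|M\|_{HS}^2\leq p$, and for a symmetric $A$ put
$$
\kappa_p(A)=\sup_{M\in\cM_p}\tr(AM).
$$
In terms of the singular values $s_1\geq s_2\geq...$ of $A$, this is equivalent to $\sum_{i\leq p}s_i+\sqrt p\,(\sum_{i>p}s_i^2)^{1/2}$.

\vskip0.2cm
\noindent{\bf Theorem B.} {\it There are absolute constants $C_1$ and $C_2$ such that for every isotropic, log-concave $X$, every symmetric $A$, every closed convex set $K$ and every $p\geq2$,
$$
Pr\left(X\in K\ \ {\rm and}\ \ |\inr{AX,X}-\tr A|>C_1\kappa_p(A)+\sup_{z\in K\cap C_2\cZ_p}|\inr{Az,z}|\right)\leq2e^{-p}.
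$$}

Here a supremum over the empty set is $0$. The two terms in Theorem B are precisely those that govern the decoupled form.

\vskip0.2cm
\noindent{\bf Theorem C.} {\it Let $X$ be isotropic and log-concave and let $X'$ be an independent copy of $X$. For every symmetric $A$ and $p\geq2$,
$$
\|\inr{AX,X}-\tr A\|_{L_p}\leq C\|\inr{AX,X'}\|_{L_p}
$$
and
$$
\|\inr{AX,X'}\|_{L_p}\sim\kappa_p(A)+\sup_{z\in\cZ_p}|\inr{Az,z}|,
$$
where all the constants are absolute.}
\vskip0.2cm

For $p=2$ this is Letwin's variance bound, up to the value of the constant. For independent coordinates, moment estimates of this kind go back to Lata{\l}a \cite{Lat}. The first inequality cannot be reversed, as the uniform measure on a Euclidean ball and $A=I$ show.

Behind these results is a description of rare events, which does not involve quadratic forms in its hypothesis.

\vskip0.2cm
\noindent{\bf Theorem D.} {\it There are absolute constants $C_1$, $C_2$ and $C_3$ with the following property. Let $\mu$ be an isotropic, log-concave measure on $\R^n$, let $p\geq2$ and let $E$ be a Borel set with $\mu(E)\geq e^{-p}$. Use coordinates with respect to any orthonormal basis. Then there are random vectors $X$ and $Y$ on a common probability space, $X$ with law $\mu$ and $Y$ bounded with values in $E$, such that
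\begin{description}
\item{1.} $b=\E Y$ belongs to $C_2\cZ_p$.
\item{2.} $\displaystyle\sum_{i=1}^n\frac{\E(Y_i-b_i-X_i)^2}{\log(e+i/p)}\leq C_3p$.
\item{3.} If $|a_1|\geq...\geq|a_n|$ and $A={\rm diag}(a_i)$, then
$\left|\sum_{i=1}^na_i(\var(Y_i)-1)\right|\leq C_1\kappa_p(A)$.
\end{description}}

In \cite{M05} each function is decomposed into a bounded part and a large part. Here we decompose the measure instead. A single translation $b$ accounts for the heavy tails, and what is left is subgaussian in a slowly varying weighted norm. The logarithmic weights appear in (2), but not in (3), and this is why Theorems A, B and C are free of logarithms.

The proof relies on three recent preprints, whose results are stated in Section \ref{sec:prelim}: the KLS theorem, the logarithmic Sobolev inequality for subgaussian log-concave measures \cite{OAI}, and an information inequality from H.~Zhang's proof of the comparison of weak and strong moments \cite{Zha}.

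Two limitations should be mentioned. We treat only squares, and not the other powers studied in \cite{M05}. Also, Theorem C is the estimate for quadratic forms suggested by the concentration conjecture of Lata{\l}a and Wojtaszczyk \cite{LW}, which predicts that $\mu(E+C\cZ_p)\geq1/2$ whenever $\mu(E)\geq e^{-p}$. We do not prove that conjecture. For general sets, Theorem D gives it only after adding an ellipsoid with semi-axes $C\sqrt{p\log(e+i/p)}$.

\section{Preliminary Results} \label{sec:prelim}
Throughout, $c$ and $C$ are positive absolute constants which may differ at each occurrence, and $a\sim b$ means that $ca\leq b\leq Ca$. The measure $\mu$ is isotropic and log-concave on $\R^n$ and $X$ has law $\mu$. We use the standard regularity of moments (see \cite{BGVV}):
\begin{equation} \label{eq:reg}
\cZ_p\subset\cZ_q\subset C(q/p)\cZ_p,\qquad1\leq p\leq q.
\end{equation}

Relative entropy is denoted by $D(\nu\|\xi)$ and mutual information by $I(U;Y)$. Neither increases when a Markov kernel is applied. We need the Gibbs inequality
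\begin{equation} \label{eq:gibbs}
\int f\,d\nu\leq D(\nu\|\xi)+\log\int e^f d\xi
\end{equation}
and the chain rule: if $Y$ has law $\nu$, and conditional law $\nu_U$ given $U$, then
\begin{equation} \label{eq:chain}
\E D(\nu_U\|\xi)=D(\nu\|\xi)+I(U;Y).
\end{equation}

\begin{Lemma} \label{lemma:bary}
If $p\geq2$ and $D(\nu\|\mu)\leq4p$, then the barycenter of $\nu$ belongs to $C\cZ_p$.
\end{Lemma}
\proof Let $\|\inr{X,t}\|_{L_p}=1$. Expanding the exponential and using \eqref{eq:reg}, we get $\E\exp(cp|\inr{X,t}|)\leq2e^p$. By \eqref{eq:gibbs}, $cp\int\inr{x,t}d\nu\leq6p$.
\endproof

Here are the three results on which the argument rests.

\begin{Theorem} \label{thm:KLS} \cite{SZ,BKL}
For every isotropic, log-concave $\mu$ and every locally Lipschitz $f$, $\var_\mu(f)\leq C\int|\nabla f|^2d\mu$.
\end{Theorem}

\begin{Theorem} \label{thm:LSI} \cite{OAI}
Let $\zeta$ be a centered log-concave probability measure with a density on a Euclidean space, and assume that $\|\inr{\cdot,v}\|_{\psi_2(\zeta)}\leq a|v|$ for every $v$. Then ${\rm Ent}_\zeta(f^2)\leq Ca^2\int|\nabla f|^2d\zeta$ for every smooth, compactly supported $f$.
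\end{Theorem}

By the Otto--Villani theorem \cite{OV,BGL}, the quadratic Wasserstein distance to such a measure satisfies
\begin{equation} \label{eq:T2}
W_2^2(\xi,\zeta)\leq Ca^2D(\xi\|\zeta)\qquad\mbox{for every }\xi.
\end{equation}

\begin{Theorem} \label{thm:Zhang} \cite[Proposition 2.2]{Zha}
Fix affine functions $v_1,...,v_\ell$ on $\R^n$ and a probability measure $\rho$ on $\{1,...,\ell\}$. For a compactly supported $\xi$, let $R_\xi(h)$ be the supremum of $\E v_L(Y)$ over all couplings in which $L$ has law $\rho$, $Y$ has law $\xi$ and $I(L;Y)\leq h$. If $\mu_0$ is log-concave and compactly supported and $D(\nu\|\mu_0)<\infty$, then for $h\geq0$ and $\delta>0$,
$$
R_\nu(h+\delta)-R_\nu(\delta)\leq\left(1+\frac{D(\nu\|\mu_0)}{\delta}\right)\left(R_{\mu_0}(h)-R_{\mu_0}(0)\right).
$$
\end{Theorem}

Finally, we collect some standard facts on Gaussian smoothing and diffusions (see \cite{BaGL}). Let $G$ be a standard Gaussian vector independent of $X$, and let $\tmu=e^{-V}dx$ be the law of $X+G$. The function $V$ is smooth and convex, and
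\begin{equation} \label{eq:post}
\varphi(x):=\E(X\,|\,X+G=x)=x-\nabla V(x),\qquad\nabla\varphi(x)={\rm Cov}(X\,|\,X+G=x).
\end{equation}
Hence both $\nabla^2V$ and $\nabla\varphi$ lie between $0$ and $I$. By Theorem \ref{thm:KLS} there is an absolute constant $\lambda>0$ for which $\lambda\var_{\tmu}(f)\leq\int|\nabla f|^2d\tmu$.

Let $(P_t)$ be the semigroup of the diffusion $dO_t=-\nabla V(O_t)dt+\sqrt2\,dW_t$, which is reversible with respect to $\tmu$. Then
\begin{equation} \label{eq:semi}
\var_{\tmu}(P_tf)\leq e^{-2\lambda t}\var_{\tmu}(f),\qquad\|P_tf\|_{\rm lip}\leq\|f\|_{\rm lip},
\end{equation}
where the second inequality is a consequence of the convexity of $V$.

\section{Decomposing rare events} \label{sec:main}
In this section we prove Theorem D. Fix $p\geq2$, the set $E$ and the basis. Let $m_i$ be the smallest integer $m\geq1$ for which $i\leq2^mp$. Then $m_i\sim\log(e+i/p)$ and
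\begin{equation} \label{eq:sum}
\sum_{i=1}^n4^{-m_i}\leq p.
\end{equation}
Set $\inr{x,y}_w=\sum_ix_iy_i/m_i$, let $|\ |_w\leq|\ |$ be the corresponding norm, and let $\cW$ be the quadratic Wasserstein distance for that norm. If $\xi$ has barycenter $b$, denote by $\bar\xi$ its translate by $-b$.

\begin{Definition}
A probability measure $\xi$ is $s$-subgaussian if for every $v\in\R^n$, $\int\exp(\inr{v,x}_w)d\bar\xi(x)\leq\exp(s|v|_w^2/2)$.
\end{Definition}

Choose a Euclidean ball $\Omega$ so large that $\mu_0=\mu(\cdot\,|\,\Omega)$ satisfies
\begin{equation} \label{eq:mu0}
\mu_0\leq2\mu,\qquad\mu_0(E)\geq e^{-2p},\qquad\cW(\mu,\mu_0)\leq1.
\end{equation}

The proof has three steps. We find a subgaussian measure of entropy $O(p)$ on $E$, show that it is close to a translate of $\mu$, and then use the Jacobian of the optimal transport map to compare the variances.

We begin by showing that a limited amount of information cannot produce a large correlation with $X$. The idea that a log-concave vector is subgaussian up to an exponentially small $L_2$ remainder is taken from Brazitikos \cite{Bra}. We need a version in which the truncation level depends on the coordinate, and derive it from the forward--backward decomposition of Lyons and Zheng \cite{LZ}. Put
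$$
\tau=\lambda^{-1}\log2,\qquad t_i=\tau m_i,\qquad r_i=P_{t_i}x_i,
$$
where $x_i$ is the $i$-th coordinate function, and let $r=(r_i)_{i=1}^n$. By \eqref{eq:semi} and \eqref{eq:sum},
\begin{equation} \label{eq:r}
\int|r|^2d\tmu\leq2p.
\end{equation}

\begin{Lemma} \label{lemma:corr}
There is an absolute constant $C_0$ such that if $X_0$ has law $\mu_0$ and $\Theta$ is a bounded random vector with $I(\Theta;X_0)\leq h$, then
$$
\E\inr{\Theta,X_0}_w\leq C_0\sqrt{h+p}\,\left(\E|\Theta|_w^2\right)^{1/2}.
$$
\end{Lemma}

\proof Run the diffusion from its stationary law up to time $t_*=\max t_i$. The reversed path solves the same equation, driven by some Brownian motion $W'$. In the $i$-th coordinate,
\begin{align*}
O^i_{t_i}-O^i_0&=\sqrt2\,W^i_{t_i}-\int_0^{t_i}\partial_iV(O_t)dt,\\
O^i_0-O^i_{t_i}&=\sqrt2\,(W'^i_{t_*}-W'^i_{t_*-t_i})-\int_0^{t_i}\partial_iV(O_t)dt.
\end{align*}
Subtracting, the vector $(O^i_0-O^i_{t_i})_{i=1}^n$ equals $(G_1-G_2)/\sqrt2$, where each of $G_1,G_2$ is a centered Gaussian vector with covariance ${\rm diag}(t_i)$. Its conditional expectation given $O_0$ is $O_0-r(O_0)$. The Jensen and Cauchy--Schwarz inequalities therefore give
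\begin{equation} \label{eq:subg}
\int\exp\left(\inr{v,x-r(x)}_w\right)d\tmu(x)\leq\exp(\tau|v|_w^2),\qquad v\in\R^n.
\end{equation}

Let $O=X_0+G$, with $G$ independent of $(X_0,\Theta)$, and set $\beta^2=\E|\Theta|_w^2$. By \eqref{eq:chain} and \eqref{eq:mu0}, the conditional law of $O$ given $\Theta$ has mean entropy at most $h+1$ relative to $\tmu$. Applying \eqref{eq:gibbs} and \eqref{eq:subg} conditionally on $\Theta$, for every $\alpha>0$,
$$
\alpha\E\inr{\Theta,O-r(O)}_w\leq h+1+\tau\alpha^2\beta^2.
$$
Thus $\E\inr{\Theta,O-r(O)}_w\leq2\beta\sqrt{\tau(h+1)}$. The law of $O$ is at most $2\tmu$, so \eqref{eq:r} gives $\E\inr{\Theta,r(O)}_w\leq2\beta\sqrt p$. Adding the two estimates proves the claim, since $\E\inr{\Theta,O}_w=\E\inr{\Theta,X_0}_w$.
\endproof

Next, any measure can be split into subgaussian pieces. The following lemma is a restatement of the classical optimality condition for maximum likelihood Gaussian mixtures \cite{Lin}.

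\begin{Lemma} \label{lemma:split}
Let $Y$ be a bounded random vector and let $s>0$. One can couple $Y$ with a bounded random vector $U$ so that $\E(Y|U)=U$, the conditional law of $Y$ given $U$ is almost surely $s$-subgaussian, and
$$
I(U;Y)\leq\frac{\E|U-\E Y|_w^2}{2s}.
$$
\end{Lemma}

\proof Let $\xi$ be the law of $Y$, let $S$ be the convex hull of its support, and put $k(y,z)=\exp(-|y-z|_w^2/2s)$. By compactness there is a probability measure $\pi$ on $S$ which maximizes $\E\log g(Y)$, where $g(y)=\int k(y,z)d\pi(z)$. Differentiating along the segment from $\pi$ to $\delta_z$ shows that
$$
H(z):=\int\frac{k(y,z)}{g(y)}d\xi(y)\leq1
$$
for $z\in S$. The same is true for every $z\in\R^n$, because projecting $z$ onto $S$ can only increase $k(y,z)$ for $y\in S$. Since $\int Hd\pi=1$, we have $H=1$ almost everywhere with respect to $\pi$.

Let $(Y,U)$ have density $k/g$ with respect to $\xi\otimes\pi$. Its marginals are $\xi$ and $\pi$, and the inequality $H(U+sv)\leq1$ reads
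$$
\E\left(\exp(\inr{v,Y-U}_w)\,|\,U\right)\leq\exp(s|v|_w^2/2).
$$
This proves the first two assertions. Comparing $\pi$ with the point mass at $\E Y$ gives $\E\log g(Y)\geq-\E|Y-\E Y|_w^2/2s$. Hence
$$
I(U;Y)=\E\log\frac{k(Y,U)}{g(Y)}\leq\frac{\E|Y-\E Y|_w^2-\E|Y-U|_w^2}{2s}=\frac{\E|U-\E Y|_w^2}{2s}.
$$
\endproof

If Lemma \ref{lemma:split} is applied just once to $\mu_0(\cdot\,|E)$, its information bound can be much larger than $p$. The key observation is that one may halve the subgaussian parameter repeatedly, at a summable cost.

\begin{Lemma} \label{lemma:piece}
There is an absolute constant $s_0\geq C_0^2$ for which one can find an $s_0$-subgaussian probability measure $\nu$ with $\nu(E)=1$ and $D(\nu\|\mu_0)\leq3p$.
\end{Lemma}

\proof Suppose that $\xi$ is $s$-subgaussian and $D(\xi\|\mu_0)\leq3p$. Let $Y$ have law $\xi$ and mean $b$, and apply Lemma \ref{lemma:split} with the parameter $s/2$. Put $h=I(U;Y)$ and $\beta^2=\E|U-b|_w^2$, so that $\beta^2\geq sh$. We claim that if $s$ exceeds an absolute constant, then
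\begin{equation} \label{eq:cost}
h\leq Cps^{-1/3}.
\end{equation}

Assume that $h>0$. Let $\Theta$ be the conditional expectation of $U-b$ with respect to a finite partition of the range of $U$, and set $\beta_*^2=\E|\Theta|_w^2$. Use Theorem \ref{thm:Zhang} with the law of $\Theta$ as $\rho$ and with the functions $v_\theta(x)=\inr{\theta,x-b}_w$. Since $I(\Theta;Y)\leq h$ and $\E(Y|U)=U$, we have $R_\xi(h+\delta)\geq\beta_*^2$. Since $\xi$ is $s$-subgaussian, \eqref{eq:gibbs} gives
$$
R_\xi(\delta)\leq\inf_{\alpha>0}\left(\frac\delta\alpha+\frac{s\alpha\beta_*^2}2\right)=\beta_*\sqrt{2s\delta}.
$$
Finally, $\E\Theta=0$, so $R_{\mu_0}(0)=0$, and $R_{\mu_0}(h)\leq C_0\beta_*\sqrt{h+p}$ by Lemma \ref{lemma:corr}. As the mesh of the partition tends to zero $\beta_*\to\beta$, and we obtain
$$
\sqrt{sh}\leq\beta\leq\sqrt{2s\delta}+C_0\left(1+\frac{3p}\delta\right)\sqrt{h+p}.
$$
The choice $\delta=h/8$ yields $\sqrt{sh}\leq2C_0(1+24p/h)\sqrt{h+p}$. For large $s$ this rules out $h\geq p$, and for $h<p$ it is \eqref{eq:cost}.

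By \eqref{eq:chain}, one of the conditional laws $\xi'$ of $Y$ given $U$ is $(s/2)$-subgaussian, absolutely continuous with respect to $\xi$, and satisfies
$$
D(\xi'\|\mu_0)\leq D(\xi\|\mu_0)+Cps^{-1/3}.
$$
Choose $s_0\geq C_0^2$ so large that this applies to every $s\geq s_0$ and that $C\sum_{j\geq1}(2^js_0)^{-1/3}\leq1$. The measure $\mu_0(\cdot\,|E)$ has entropy at most $2p$ relative to $\mu_0$. It is compactly supported, and therefore $2^Js_0$-subgaussian for some $J$. After $J$ halving steps we reach $\nu$, and the entropy never exceeds $3p$ along the way.
\endproof

The second step is to show that all subgaussian measures of small entropy have nearly the same shape. Making a log-concave measure subgaussian by a convex reweighting, in order to apply Theorem \ref{thm:LSI}, is an idea attributed in \cite{Bra} to Song and X.~Zhang. We implement it by an entropy projection \cite{Csi}.

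\begin{Lemma} \label{lemma:shape}
If $\xi_1$ and $\xi_2$ are $s$-subgaussian and $D_j=D(\xi_j\|\mu_0)<\infty$, then
$$
\cW^2(\bar\xi_1,\bar\xi_2)\leq Cs(D_1+D_2+1).
$$
\end{Lemma}

\proof All Euclidean notions in this proof refer to $\inr{\ ,\ }_w$. Let $\ell$ be a line through the origin which contains the difference of the two barycenters. Along $\ell$ both measures have variance at most $s$, so this direction contributes at most $4s$ to the cost of any coupling of $\bar\xi_1$ and $\bar\xi_2$. It is thus enough to couple the projections onto $\ell^\perp$, and we may assume that $n\geq2$.

The projections of $\xi_1$ and $\xi_2$ have the same barycenter, which we take as the origin. Denote them by $\xi_1'$ and $\xi_2'$, and let $\mu'$ be the projection of $\mu_0$. Then $\mu'$ is log-concave and compactly supported, and $D(\xi_j'\|\mu')\leq D_j$.

For $v\in\ell^\perp$, the function $g_v(x)=\exp(\inr{v,x}_w)-2\exp(s|v|_w^2/2)$ is convex, and $\int g_vd\xi_j'\leq-1$. Given a finite set $S\subset\ell^\perp$, minimize
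$$
N(\alpha)=\int\exp\Big(-\sum_{v\in S}\alpha_vg_v\Big)d\mu'
$$
over $\alpha\in[0,\infty)^S$. By \eqref{eq:gibbs}, $\log N(\alpha)\geq\sum_v\alpha_v-D_1$, so the minimum is attained, and it is at most $N(0)=1$. For a minimizer, the probability measure $\zeta_S=N(\alpha)^{-1}\exp(-\sum\alpha_vg_v)\mu'$ is log-concave. The first order conditions give $\int g_vd\zeta_S\leq0$ for $v\in S$. Moreover,
$$
D(\xi_j'\|\zeta_S)=D(\xi_j'\|\mu')+\sum_{v\in S}\alpha_v\int g_vd\xi_j'+\log N(\alpha)\leq D_j.
$$

Let $S$ increase to a dense set and let $\zeta$ be a weak limit point of the $\zeta_S$, all of which are supported in one compact set. Then $\zeta$ is log-concave, $\int g_vd\zeta\leq0$ for every $v$, and $D(\xi_j'\|\zeta)\leq D_j$ by lower semicontinuity. In particular, $\zeta$ is not supported on a hyperplane of $\ell^\perp$, so it has a density. After centering, it satisfies the assumption of Theorem \ref{thm:LSI} with $a=C\sqrt s$. By \eqref{eq:T2}, $\cW^2(\xi_j',\zeta)\leq CsD_j$, and the triangle inequality completes the proof.
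\endproof

\begin{Corollary} \label{cor:close}
The measure $\nu$ of Lemma \ref{lemma:piece} satisfies $D(\nu\|\mu)\leq4p$ and $\cW^2(\mu,\bar\nu)\leq Cp$.
\end{Corollary}

\proof The first claim follows from $\mu_0\leq2\mu$. For the second, let $X_0$ have law $\mu_0$ and apply Lemma \ref{lemma:split} to it with $s=s_0$. Set $h=I(U;X_0)$ and $\beta^2=\E|U-\E X_0|_w^2$. Lemma \ref{lemma:corr} for $\Theta=U-\E X_0$ gives
$$
2s_0h\leq\beta^2\leq C_0^2(h+p).
$$
Since $s_0\geq C_0^2$, we have $h\leq p$ and $\beta^2\leq Cp$. Also, $|\E X_0|_w\leq1$ by \eqref{eq:mu0}. Let $\xi_U$ be the conditional law of $X_0$ given $U$, so that $\E D(\xi_U\|\mu_0)=h$. By the convexity of $\cW^2$ under mixtures and Lemma \ref{lemma:shape},
$$
\cW^2(\mu_0,\bar\nu)\leq2\E|U|_w^2+2\E\cW^2(\bar\xi_U,\bar\nu)\leq Cp.
$$
It remains to recall that $\cW(\mu,\mu_0)\leq1$.
\endproof

Corollary \ref{cor:close} controls the part of a change in variance which is quadratic in the displacement. For the linear part we use the Jacobian remainder in the displacement convexity of entropy, as in \cite{CE}.

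\begin{Lemma} \label{lemma:var}
Let $Y$ have the law $\nu$ of Lemma \ref{lemma:piece}. If $\sum_i\eps_i^2\leq p$ and $\eps_i^2\leq2^{1-m_i}$ for every $i$, then
$$
\Big|\sum_{i=1}^n\eps_i(\var(Y_i)-1)\Big|\leq Cp.
$$
\end{Lemma}

\proof Let $\tnu$ be the law of $Y+G$, with $G$ independent of $Y$. In this proof $\E$ denotes integration with respect to $\tmu$. Let $\Phi$ be the optimal map from $\tmu$ to $\tnu$ for the cost $|x-y|_w^2$. Both densities are smooth and positive on $\R^n$, so $\Phi$ is a smooth diffeomorphism \cite{CF}. Let $b$ be the barycenter of $\nu$ and put $u(x)=\Phi(x)-b-x$. Convolution increases neither $\cW$ nor relative entropy, and $\Phi-b$ is the optimal map onto the centered version of $\tnu$. Thus Corollary \ref{cor:close} gives
\begin{equation} \label{eq:u}
\E|u|_w^2\leq Cp,\qquad D(\tnu\|\tmu)\leq4p.
\end{equation}
In the coordinates $x_i/\sqrt{m_i}$ the map $\Phi$ is the gradient of a convex function. Therefore
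$$
\partial_ju_i=\sqrt{m_i/m_j}\,N_{ij},
$$
where $N=N(x)$ is symmetric and $I+N$ is positive definite.

Note that ${\rm div}\,\Phi=\tr(I+N)\geq0$, and that $\Phi$ and $\nabla V$ belong to $L_2(\tmu)$. Integrating by parts against cutoff functions which increase to $1$, we get $\E\,{\rm div}\,\Phi=\E\inr{\Phi,\nabla V}<\infty$. Hence $N$ is integrable and $\E\tr N=\E\inr{\Phi-x,\nabla V}$. By the change of variables formula and the convexity of $V$,
\begin{align} \label{eq:jac}
4p\geq D(\tnu\|\tmu)&=\E\left(V(\Phi)-V-\log\det(I+N)\right)\nonumber\\
&\geq\E\left(\tr N-\log\det(I+N)\right).
\end{align}
If $S$ is symmetric and $\|S\|\leq1/2$, then $(I-S)(I+N)$ has positive eigenvalues. Applying $\log t\leq t-1$ to them, and using $-t-\log(1-t)\leq t^2$ for $|t|\leq1/2$,
$$
\tr(SN)\leq\tr N-\log\det(I+N)+\|S\|_{HS}^2.
$$
After symmetrizing, rescaling and changing signs, it follows from \eqref{eq:jac} that for any matrix field $S$,
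\begin{equation} \label{eq:young}
\sup_x\|S(x)\|\leq C\ \ {\rm and}\ \ \E\|S\|_{HS}^2\leq Cp\quad\Longrightarrow\quad\Big|\E\sum_{i,j}S_{ij}N_{ij}\Big|\leq C'p.
\end{equation}

Now, $\var(Y_i)-1=2\E x_iu_i+\E u_i^2$. Put $f_i=\int_0^{t_i}P_tx_i\,dt$. The generator of the diffusion maps $f_i$ to $r_i-x_i$, and so
$$
\E x_iu_i=\E r_iu_i+\E\inr{\nabla f_i,\nabla u_i}.
$$
The integration by parts is justified by cutoffs, because $\nabla f_i$ is bounded, $u_i\in L_2$ and $\nabla u_i\in L_1$. Since $|\eps_i|m_i\leq C$, \eqref{eq:r} and \eqref{eq:u} imply that
$$
\sum_i|\eps_i|\left(\E u_i^2+2\E|r_iu_i|\right)\leq Cp.
$$
The remaining term is $2\E\sum_{i,j}S_{ij}N_{ij}$, where $S_{ij}=\eps_i\sqrt{m_i/m_j}\,\partial_jf_i$. It suffices to verify the two conditions in \eqref{eq:young}.

Let $J_t$ be the matrix with rows $\nabla P_tx_i$. By \eqref{eq:semi}, applied to linear functions, $\|J_t\|\leq1$. We have
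$$
S=\int_0^\infty L_tJ_t\,{\rm diag}(m_j^{-1/2})\,dt,\qquad L_t={\rm diag}\left(\eps_i\sqrt{m_i}\,1_{\{t<\tau m_i\}}\right).
$$
As $|\eps_i|\sqrt{m_i}\leq C2^{-m_i/3}$, we get $\|L_t\|\leq C2^{-t/3\tau}$, and therefore $\|S\|\leq C$.

For the Hilbert--Schmidt norm, observe that by \eqref{eq:semi},
$$
\E|\nabla f_i|^2=\E f_i(x_i-r_i)\leq4/\lambda.
$$
Thus the entries with $m_i\leq6m_j$ contribute at most $6\sum_i\eps_i^2\E|\nabla f_i|^2\leq Cp$. Next, fix $j$ and keep only the rows with $m_i>6m_j$. On these rows the norm of $L_t$ is at most
$$
C2^{-\max\{t/\tau,6m_j\}/3}\leq C2^{-t/6\tau}2^{-m_j}.
$$
The corresponding part of the $j$-th column of $S$ then has Euclidean norm at most $C2^{-m_j}$. By \eqref{eq:sum}, these entries also contribute at most $Cp$.
\endproof

\noindent{\bf Proof of Theorem D.} Let $Y$ have the law $\nu$ of Lemma \ref{lemma:piece}. Assertions (1) and (2) follow from Corollary \ref{cor:close} and Lemma \ref{lemma:bary}.

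For (3), assume that $\kappa=\kappa_p(A)>0$ and let $\ell=\lfloor2p\rfloor$. Testing $\kappa_p$ on a diagonal matrix whose first $\min\{\ell,n\}$ entries are $\pm1/\sqrt2$ gives $\sum_{i\leq\ell}|a_i|\leq\sqrt2\kappa$. For $i\leq\ell$ we have $m_i=1$, so $\var(Y_i)\leq s_0$. These indices thus contribute at most $C\kappa$.

For $i>\ell$, monotonicity gives $|a_i|\leq\sqrt2\kappa/\ell\leq\sqrt2\kappa/p$. Let $\alpha^2=\sum_{i>\ell}a_i^2$. Testing $\kappa_p$ on ${\rm diag}(a_i1_{\{i>\ell\}})$ divided by $\max\{\sqrt2\kappa/p,\alpha/\sqrt p\}$ shows that $\alpha^2\leq2\kappa^2/p$. Consequently, for $i>\ell$,
$$
ia_i^2\leq\ell a_i^2+\alpha^2\leq4\kappa^2/p.
$$
The numbers $\eps_i=(p/2\kappa)a_i1_{\{i>\ell\}}$ satisfy $\sum\eps_i^2\leq p$, and $\eps_i^2\leq p/i\leq2^{1-m_i}$ for $i>\ell$. By Lemma \ref{lemma:var}, the indices $i>\ell$ contribute at most $C\kappa$ as well.
\endproof

\section{Applications} \label{sec:applications}

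The localized deviation inequality is an immediate outcome of Theorem D.

\vskip0.2cm
\noindent{\bf Proof of Theorem B.} Let $C_1,C_2$ be as in Theorem D, let $\theta$ be the threshold in the statement, and suppose that
$$
E=\{x\in K:\inr{Ax,x}-\tr A>\theta\}
$$
has measure at least $e^{-p}$. Apply Theorem D in an eigenbasis of $A$, ordered by decreasing absolute value of the eigenvalues $a_i$. Since $K$ is closed and convex, $b\in K\cap C_2\cZ_p$. But then
$$
\theta<\E\inr{AY,Y}-\tr A=\inr{Ab,b}+\sum_{i=1}^na_i(\var(Y_i)-1)\leq\theta,
$$
which is impossible. The same argument applies to $-A$.
\endproof

\subsection{Suprema of quadratic processes and dependent samples}

To use Theorem B along a chain we have to estimate $\kappa_p$ on its links.

\begin{Lemma} \label{lemma:link}
For any matrices $B,B'$ of the same size and every integer $p\geq2$,
$$
\kappa_p(B^TB-B'^TB')\leq C\|B-B'\|_{(p)}\|B+B'\|_{HS}.
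$$
\end{Lemma}

\proof Let $\Delta=B-B'$, and let $P$ be the orthogonal projection onto the span of its $p$ leading left singular vectors (or of all of them, if there are fewer). If $M\in\cM_p$ then $0\leq M^2\leq I$ and $\tr M^2\leq p$, so $\|\Delta M\|_{HS}\leq\|P\Delta\|_{HS}$. Since $M$ is symmetric,
$$
\tr\left((B^TB-B'^TB')M\right)=\tr\left((B+B')^T\Delta M\right)\leq\|B+B'\|_{HS}\|P\Delta\|_{HS}.
$$
Let $g$ be a standard Gaussian vector in the range of $P$, independent of $X$. Integrating in the two possible orders,
$$
c\sqrt p\,\|P\Delta\|_{HS}\leq c\sqrt p\,\big\||P\Delta X|\big\|_{L_p}\leq\|\inr{\Delta X,g}\|_{L_p}\leq\big\||g|\big\|_{L_p}\|\Delta\|_{(p)}.
$$
The range of $P$ has dimension at most $p$, so $\||g|\|_{L_p}\leq C\sqrt p$.
\endproof

\noindent{\bf Proof of Theorem A.} We may assume that $d=d_{HS}(\cB)$ and $\Lambda_u$ are finite and positive. Take an almost optimal sequence $(\cB_s)$, and let $s_1$ be the first integer with $2^{s_1}\geq u$. For $B\in\cB$ and $s\geq s_1$, let $B_s$ be a nearest point to $B$ in $\cB_s$ with respect to $\|\ \|_{(2^s)}$. Set $B_{s_1-1}=0$ and $p_s=2^{s+2}$. Then $B_s\to B$, and by \eqref{eq:reg},
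\begin{equation} \label{eq:links}
\sup_{B\in\cB}\sum_{s\geq s_1}\|B_s-B_{s-1}\|_{(p_s)}\leq C\Lambda_u=:\Lambda.
\end{equation}

Let $R>0$ be a number to be chosen. For a link $\Delta=B_s-B_{s-1}$, apply Theorem B with
$$
A=B_s^TB_s-B_{s-1}^TB_{s-1},\qquad K=\{x:|B_{s-1}x|\leq R\},\qquad p=p_s.
$$
If $z\in K\cap C_2\cZ_{p_s}$, then
$$
|\inr{Az,z}|=|\inr{\Delta z,2B_{s-1}z+\Delta z}|\leq C\|\Delta\|_{(p_s)}(R+\Lambda).
$$
Together with Lemma \ref{lemma:link}, this gives an absolute constant $C_4$ such that, outside an event of probability $2e^{-p_s}$,
\begin{equation} \label{eq:implication}
|B_{s-1}X|\leq R\quad\Longrightarrow\quad|Z_{B_s}-Z_{B_{s-1}}|\leq C_4\|B_s-B_{s-1}\|_{(p_s)}(d+R+\Lambda).
\end{equation}
There are at most $2^{2^{s+1}}$ links at level $s$, and $\sum_{s\geq s_1}2\cdot2^{2^{s+1}}e^{-p_s}\leq4e^{-2u}\leq e^{-u}$. Hence, with probability at least $1-e^{-u}$, \eqref{eq:implication} holds for every link.

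Choose $R=(C_4+1)(d+\Lambda)$. We show by induction that on this event $|B_sX|\leq R$ for all $B$ and $s$. This is trivial for $s=s_1-1$. If it is true for all indices smaller than $s$, then \eqref{eq:implication} and \eqref{eq:links} give
\begin{equation} \label{eq:ZBs}
|Z_{B_s}|\leq C_4\Lambda(d+R+\Lambda),
\end{equation}
and therefore
$$
|B_sX|^2\leq d^2+C_4(C_4+2)\Lambda(d+\Lambda)\leq R^2.
$$
Thus \eqref{eq:ZBs} holds for every $s$, and letting $s\to\infty$ proves the tail estimate. The bound on the expectation follows by integration, because $\Lambda_u\leq Cu\Lambda_2$.
\endproof

Let us return to \eqref{eq:emp}. Let $\Gamma$ be a random $k\times n$ matrix with rows $X_1,...,X_k$, and define a norm on $\R^n$ by
$$
\|t\|_{\psi_2}=\sup_{a\in S^{k-1}}\|\inr{\Gamma t,a}\|_{\psi_2}.
$$
When the rows are centered, independent and identically distributed, this is equivalent to $\|\inr{X_1,t}\|_{\psi_2}$, the norm used in \cite{M05,M10}.

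\begin{Corollary} \label{cor:dependent}
Assume that $\Gamma$ is isotropic and log-concave as a vector in $\R^{kn}$.
\begin{description}
\item{1.} Let $T\subset\R^n$, $u\geq2$, $d=\sup_{t\in T}|t|$ and $\Lambda=\gamma_2(T,\psi_2)+ud$. With probability at least $1-e^{-u}$,
$$
\sup_{t\in T}\left|\frac1k\sum_{i=1}^k\inr{X_i,t}^2-|t|^2\right|\leq C\left(\frac{d\Lambda}{\sqrt k}+\frac{\Lambda^2}k\right).
$$
\item{2.} Let $K\subset\R^n$ be a symmetric convex body and let $\rho>0$ satisfy $\gamma_2(K\cap\rho S^{n-1},\psi_2)\leq c\rho\sqrt k$. With probability at least $1-2\exp(-c\sqrt k)$,
$$
{\rm diam}(K\cap\ker\Gamma)\leq2\rho.
$$
\end{description}
\end{Corollary}

\proof Let $B_t:\R^{kn}\to\R^k$ be the map $\Gamma\to\Gamma t$. It is linear in $t$, and
$$
\|B_t\|_{HS}=\sqrt k|t|,\qquad\|B_t\|_{(p)}\leq C\min\{\sqrt p\,\|t\|_{\psi_2},\,p|t|\}.
$$
The first part is thus a case of Theorem A. For the second, take $T=K\cap\rho S^{n-1}$ and let $u$ be a small multiple of $\sqrt k$. (If this is smaller than $2$, the claim is trivial for a suitable $c$.) Then $|\Gamma t|^2\geq k\rho^2/2$ on $T$. The convex set $K\cap\ker\Gamma$ contains the origin and does not meet $\rho S^{n-1}$, so it lies in the ball of radius $\rho$.
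\endproof

Neither term in the first part can be removed, as the Gaussian matrix and $T=S^{n-1}$ show.

\subsection{Decoupling}

It remains to see that the term $\kappa_p(A)$ is always present in the decoupled form. The proof uses correlated Gaussian vectors and Hermite expansions, in the spirit of the classical proofs of Grothendieck's inequality.

\begin{Lemma} \label{lemma:lower}
For every symmetric $A$ and $p\geq2$, $\kappa_p(A)\leq C\|\inr{AX,X'}\|_{L_p}$.
\end{Lemma}

\proof With $\varphi$ as in \eqref{eq:post}, put $F(y)=\E\varphi(X+y)$. Then $\|\nabla F\|\leq1$ and $\E F(G)=0$. Two applications of Jensen's inequality show that $\E f(F(G))\leq\E f(X)$ for every convex $f$. Hence, if $G'$ is an independent copy of $G$,
\begin{equation} \label{eq:jensen}
\|\inr{AF(G),F(G')}\|_{L_p}\leq\|\inr{AX,X'}\|_{L_p}.
\end{equation}
Let $\Sigma=\E\nabla F(G)=\E\,{\rm Cov}(X|X+G)$. For a unit vector $v$, the Poincar\'e inequality for $\tmu$ and the bound $0\leq\nabla\varphi\leq I$ give
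$$
1=\inr{\Sigma v,v}+\var_{\tmu}\inr{\varphi,v}\leq(1+\lambda^{-1})\inr{\Sigma v,v}.
$$
Thus $\Sigma\geq c_0I$, where $c_0=\lambda/(1+\lambda)$.

For a symmetric $H$ with $\|H\|\leq1$, let $(G,G_H)$ be jointly Gaussian standard vectors with cross-covariance $H$, and put $\Psi(H)=\E F(G)F(G_H)^T$. Gaussian interpolation gives
$$
\Psi(H)=\int_0^1\E\,\nabla F(G)\,H\,\nabla F(G_{tH})^Tdt.
$$
Since $\Psi(H)$ is symmetric, it follows that $\Psi$ maps $\cM_p$ into itself. Work in an eigenbasis of $A$. The Hermite expansion of $F_i$ gives
$$
\Psi(H)_{ii}=\sum_{j\geq1}\inr{H^{\otimes j}f_{j,i},f_{j,i}}
$$
for tensors $f_{j,i}$ which do not depend on $H$, and the term $j=1$ is $(\Sigma H\Sigma)_{ii}$. Writing $|H|=(H^2)^{1/2}$, we have for $0\leq\rho\leq1$,
\begin{equation} \label{eq:hermite}
\left|\Psi(\rho H)_{ii}-\rho(\Sigma H\Sigma)_{ii}\right|\leq\rho^2\Psi(|H|)_{ii}.
\end{equation}

Choose $M\in\cM_p$ with $\tr(AM)=\kappa_p(A)$, and set $H=c_0^2\Sigma^{-1}M\Sigma^{-1}$ and $\rho=c_0^2/2$. Then $H$ and $|H|$ belong to $\cM_p$, and so does the diagonal of $\Psi(|H|)$, with any choice of signs. By \eqref{eq:hermite},
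$$
\E\inr{AF(G),F(G_{\rho H})}=\tr(A\Psi(\rho H))\geq(\rho c_0^2-\rho^2)\kappa_p(A)=\frac{c_0^4}4\kappa_p(A).
$$
Let $h$ be the density of the law of $(G,G_{\rho H})$ with respect to that of $(G,G')$. Then $\|h\|_{L_1}=1$ and $\|h\|_{L_2}^2=\det(I-\rho^2H^2)^{-1}\leq e^p$. By interpolation, $\|h\|_{L_{p/(p-1)}}\leq\|h\|_{L_2}^{2/p}\leq e$. H\"older's inequality and \eqref{eq:jensen} complete the proof.
\endproof

\noindent{\bf Proof of Theorem C.} Set $\theta_p=\kappa_p(A)+\sup_{z\in\cZ_p}|\inr{Az,z}|$. For $q\geq p$, the inclusion $\cM_q\subset\sqrt{q/p}\,\cM_p$ and \eqref{eq:reg} show that $\theta_q\leq C(q/p)^2\theta_p$. Applying Theorem B with $K=\R^n$ at every level $q\geq p$ and integrating the tail,
\begin{equation} \label{eq:HW}
\|\inr{AX,X}-\tr A\|_{L_p}\leq C\theta_p.
\end{equation}
Each $z\in\cZ_p$ can be written as $\E f(X)X$ with $\|f\|_{L_{p/(p-1)}}\leq1$. Therefore
$$
|\inr{Az,z}|=|\E f(X)f(X')\inr{AX,X'}|\leq\|\inr{AX,X'}\|_{L_p},
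$$
and by Lemma \ref{lemma:lower}, $\theta_p\leq C\|\inr{AX,X'}\|_{L_p}$. With \eqref{eq:HW} this proves the decoupling inequality.

For the remaining estimate, apply \eqref{eq:HW} to the isotropic, log-concave vector $(X,X')$ and the form $(x,y)\to\inr{Ax,y}$. The matrix of this form has eigenvalues $\pm a_i/2$, where $a_i$ are the eigenvalues of $A$, so its $\kappa_p$ is at most $\kappa_p(A)$. The centroid body of $(X,X')$ is contained in $\cZ_p\times\cZ_p$, and by polarization $\sup_{x,y\in\cZ_p}|\inr{Ax,y}|\leq2\sup_{z\in\cZ_p}|\inr{Az,z}|$. Hence $\|\inr{AX,X'}\|_{L_p}\leq C\theta_p$.
\endproof

\end{document}
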